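\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\CP{\mathbb{CP}}
\def\E{\mathcal{E}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\MinVol}{MinVol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[A counterexample to the gap conjecture]{Bounds on the minimal volume and simplicial norms in $L^p$-bounded curvature: a counterexample to Gromov's gap conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq10$ we construct closed $n$-manifolds whose minimal volumes are positive and tend to zero. This disproves Gromov's gap conjecture, and its analogue for each $L^p$ norm of the curvature with $p\geq n/2$. Positivity comes from a bound on the simplicial norms of homology classes by the $L^{n/2}$ norm of the negative part of the Ricci curvature. In contrast, we show that the simplicial volume vanishes as soon as this norm is smaller than a constant depending only on the dimension.
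\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a closed, connected Riemannian manifold. We write $\kappa(x)$ for the largest absolute value of a sectional curvature at $x$, and $\underline{\Ric}_-(x)$ for the negative part of the smallest Ricci eigenvalue. For $n/2\leq p\leq\infty$, consider the scale invariant quantities
$$\MinVol_p(M)=\inf_g\ \Vol(g)\Bigl(\frac{1}{\Vol(g)}\int_M\kappa^p\Bigr)^{\frac{n}{2p}},\qquad \E(g)=\int_M\underline{\Ric}_-^{\,n/2}.$$
The first is nondecreasing in $p$. For $p=n/2$ it equals $\inf_g\int_M\kappa^{n/2}$. For $p=\infty$ it is Gromov's {\sl minimal volume} $\MinVol(M)$, the infimum of the volumes of the metrics with $\kappa\leq1$. This paper is about what happens when these quantities are small.

In \cite{Gr}, M.~Gromov bounded the simplicial volume $\|M\|$ by $C(n)\Vol(g)$ when $\Ric\geq-(n-1)$. He also proved an {\sl isolation theorem}: if moreover $\Vol(g)<\epsilon(n)$, then $\|M\|=0$. The same paper raises the problem known as the {\sl gap conjecture}:
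\begin{quote}
{\sl For every $n$ there is $\epsilon(n)>0$ such that $\MinVol(M^n)<\epsilon(n)$ implies $\MinVol(M^n)=0$.}
\end{quote}
For $n=2$ this follows from the Gauss--Bonnet formula. J.~Cheeger and M.~Gromov \cite{CG} showed that a manifold with small minimal volume has an F-structure of positive rank, and that the minimal volume vanishes when this structure is polarized. Their work settles the case $n=3$. X.~Rong \cite{Ro} constructed a polarized structure for $n=4$, and J.~Cheeger and X.~Rong \cite{CR} did so in all dimensions when the volume is small in terms of a bound on the diameter. To our knowledge the conjecture was open for every $n\geq5$.

Under integral assumptions, work has concentrated on inequalities. Following S.~Gallot \cite{Ga}, E.~Aubry \cite{Au} bounded $\|M\|$, and the simplicial norms of all homology classes, when the diameter is bounded and the part of the Ricci curvature below a constant is small in $L^p$ with $p>n/2$ (see also \cite{CW}). He recalled Gromov's conjecture that $\E(g)$ alone should control $\|M\|$. The recent preprint \cite{OA} proves this, even with the scalar curvature in place of the Ricci curvature. Such an inequality does not give an isolation theorem, because the simplicial volumes of $n$-manifolds are dense in $[0,\infty)$ for $n\geq4$ (N.~Heuer and C.~L\"oh \cite{HL}).

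We show that the gap conjecture is false, whereas the isolation theorem holds under the sole assumption that $\E(g)$ is small. The counterexamples rest on the following lemma.

\begin{lemma}\label{Fund}
There exist a closed, connected, oriented $8$-manifold $X$ with Pontryagin number $p_2[X]=2$ and a constant $V_0$ with the following property. For any integer $N\geq2$ and any $\eta>0$, there are a metric on $X$ with $\kappa\leq1$ and $\Vol X\leq V_0$, and disjoint compact domains $P_1,\dots,P_N\subset X$ with smooth boundary, such that
\begin{itemize}
\item[(i)] the $P_j$ are isometric to each other by orientation preserving maps,
\item[(ii)] the metric is a product on a two-sided collar of each $\partial P_j$,
\item[(iii)] $\Vol\bigl(X\setminus\bigcup_jP_j\bigr)\leq\eta$ and $\Vol_7(\partial P_1)\leq\eta$.
\end{itemize}
\end{lemma}

The Pontryagin number forces $X$ to have a definite volume. The lemma says that {\em this volume can be shared among arbitrarily many identical pieces with negligible boundary}. In a product $X\times Z$, a bordism then allows us to trade the $N$ pieces $P_j\times Z$ for a single one. This divides the volume by $N$ and preserves a nonzero characteristic number.

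The manifold $X$ is of the kind found by T.~Januszkiewicz to show that an F-structure of positive rank need not be polarizable (see \cite{CG}). Its pieces come from a Rokhlin tower for an automorphism of the $2$-torus. Rokhlin towers were used in a different way, for invariants related to the simplicial volume, by R.~Sauer \cite{Sau}.

\subsection{Bounds on the minimal volume}

\begin{theorem}\label{Main}
Let $n\geq10$ be an integer. There exist constants $c(n),C(n)>0$ and closed, connected, oriented $n$-manifolds $M_N$, $N\geq2$, such that for all $p\in[n/2,\infty]$,
$$\frac{c(n)}{N}\leq\MinVol_p(M_N)\leq\MinVol(M_N)\leq\frac{C(n)}{N}.$$
In particular, the gap conjecture is false in every dimension $n\geq10$.
\end{theorem}

A polarized F-structure of positive rank makes the minimal volume vanish \cite{CG}. So the diameter cannot be removed from the theorem of Cheeger and Rong.

\begin{corollary}
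For any $n\geq10$ and $\epsilon>0$, some closed Riemannian $n$-manifold with $\kappa\leq1$ and volume less than $\epsilon$ carries no polarized F-structure of positive rank.
\end{corollary}

\subsection{Bounds on the simplicial norms}

By an $l$-cocycle of a group $G$ we mean a real homogeneous cocycle $c:G^{l+1}\to\R$. It defines a class $[c]\in H^l(BG;\R)$, hence a class on $M$ when $G=\pi_1(M)$. The lower bound in Theorem \ref{Main} comes from the next estimate, in which the Lebesgue norm is not normalized by the volume.

\begin{theorem}\label{Norms}
Let $n\geq3$ and $1\leq l\leq n$ be integers, and let $(M^n,g)$ be closed, connected and oriented. For any bounded $l$-cocycle $c$ of $\pi_1(M)$ and any closed $(n-l)$-form $\omega$,
$$\bigl|\langle[\omega]\cup[c],[M]\rangle\bigr|\leq C(n)\,\|c\|_\infty\,\|\omega\|_{L^{n/(n-l)}}\,\E(g)^{l/n}.$$
\end{theorem}

\begin{remark}
By duality \cite{Gr}, this bounds the simplicial norm of the Poincar\'e dual of $[\omega]$. It is a counterpart, at the exponent $n/2$, of the estimates of \cite{Au}, and it needs no diameter bound and no smallness. The case $l=n$ also follows from \cite{OA}. Under pointwise curvature bounds such estimates, and their use on duals of characteristic classes, are due to Gromov \cite{Gr}.
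\end{remark}

\subsection{Vanishing of the simplicial volume}

In our examples the dual of $p_2$ has a small positive simplicial norm, on a manifold with $\kappa\leq1$ and small volume. This cannot happen to the fundamental class, even under a much weaker assumption.

\begin{theorem}\label{Isol}
Let $n\geq3$ be an integer. There exists $\epsilon(n)>0$ such that any closed, connected $(M^n,g)$ with $\E(g)<\epsilon(n)$ has a cover of multiplicity at most $n$ by connected open sets whose fundamental groups have virtually nilpotent images in $\pi_1(M)$. In particular, if $M$ is oriented then $\|M\|=0$.
\end{theorem}

The main step is a Margulis lemma for a conformal metric whose volume is controlled by $\E(g)$ (Lemma \ref{Marg}). For the metric $g$ itself, Margulis lemmas are known under a pointwise Ricci bound \cite{KW,BGT}, and under $L^p$ smallness with $p>n/2$ (see \cite{CX}).

\subsection{Remarks on the dimension}

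The bound $n\geq10$ arises as follows. The Rokhlin tower needs a torus automorphism of infinite order, hence a torus of dimension at least $2$. With the dual torus and a fibre $\CP^2$, this gives $\dim X=8$. Two more dimensions are needed to carry a bounded cohomology class. We do not know whether the gap conjecture holds for $5\leq n\leq9$, or for simply connected manifolds. We also do not know whether Theorem \ref{Isol} holds with the scalar curvature in place of the Ricci curvature.

\section{Proof of Lemma \ref{Fund}}

\noindent{\bf Notations.} Let $T=\R^2/\Z^2$, with Lebesgue measure $|\cdot|$. We give $\CP^2$ the Fubini--Study metric of volume $1$. The circle $\R/\Z$ acts on it isometrically by $\tau_t[z_0:z_1:z_2]=[e^{2\pi it}z_0:z_1:z_2]$, with generator $\xi$. We set
$$X=(\R^2\times T\times\CP^2)/\Z^2,\qquad k\cdot(x,y,z)=(x+k,\,y,\,\tau_{k\cdot y}z),$$
and let $\pi:X\to T$ be the map induced by $x$. Let $A=\bigl(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\bigr)$. Since $Ak\cdot{}^tA^{-1}y=k\cdot y$, the formula
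$$\hat A(x,y,z)=(Ax,\,{}^tA^{-1}y,\,z)$$
defines an orientation preserving diffeomorphism of $X$ which covers $A$.

\begin{lemma}
For a suitable orientation, $p_2[X]=2$.
\end{lemma}

\begin{proof}
We have $X=\mathbb{P}(L\oplus\C^2)$, where $L\to T\times T$ is the line bundle with automorphy factors $e^{2\pi ik\cdot y}$. It has the connection $d-2\pi i\,x\cdot dy$. So its Chern class $e$ is represented by $dx_1\wedge dy_1+dx_2\wedge dy_2$, and $e^2[T\times T]=2$ for the symplectic orientation.

Let $H$ be the dual of the tautological line bundle on $X$, and $t=c_1(H)$. Then $t^2(t+e)=0$ and $t^2e^2[X]=2$. The base is parallelizable, so $TX$ is stably isomorphic to $H\otimes(L\oplus\C^2)$. The total Pontryagin class is therefore $(1+(t+e)^2)(1+t^2)^2$, and
$$p_2=t^4+2t^2(t+e)^2=t^4=-t^3e=t^2e^2.\qedhere$$
\end{proof}

Let $h$ and $q$ be smooth maps from $T$ to the positive definite symmetric $2\times2$ matrices. Let $s:\R^2\to\R^2$ be smooth, with $s(x+k)=s(x)+k$ for $k\in\Z^2$. For $R>0$ we set
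\begin{equation}\label{gR}
g_R=R^2\,h(x)(dx,dx)+R^{-2}\,q(x)(dy,dy)+\bigl|dz-(s(x)\cdot dy)\,\xi\bigr|^2 .
\end{equation}
This metric is $\Z^2$-invariant, because $d(\tau_{k\cdot y}z)=(\tau_{k\cdot y})_*\bigl(dz+(k\cdot dy)\xi\bigr)$. It descends to $X$, and for any Borel set $D\subset T$,
\begin{equation}\label{vol}
\Vol\bigl(\pi^{-1}(D),g_R\bigr)=\int_D\sqrt{\det h\,\det q}\;dx .
\end{equation}
This volume does not depend on $R$.

\begin{lemma}\label{curv}
There is an absolute constant $\Lambda\geq1$ with the following property. If $q\geq Ds\;h^{-1}\,{}^tDs$ on $T$, then $g_R$ satisfies $\kappa\leq\Lambda$ for all $R\geq R_0(h,q,s)$.
\end{lemma}

\begin{proof}
Fix $x_0$ and lift $y$ to $\R^2$. Make the change of variables
$$x=x_0+R^{-1}h(x_0)^{-1/2}x',\qquad y=R\,q(x_0)^{-1/2}y',\qquad z=\tau_{s(x_0)\cdot y}\,z'.$$
The last term of \eqref{gR} becomes $|dz'-((s(x)-s(x_0))\cdot dy)\xi|^2$. By Taylor's formula, as $R\to\infty$ the metric converges in $C^2$ on $\{|x'|\leq1\}\times\R^2\times\CP^2$, uniformly in $x_0$, to
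$$|dx'|^2+|dy'|^2+\bigl|dz'-(Bx'\cdot dy')\,\xi\bigr|^2,\qquad B=\bigl(q^{-1/2}\,Ds\;h^{-1/2}\bigr)(x_0).$$
The assumption says that $B\,{}^tB\leq I$. The curvature of the limit metric at $x'=0$ does not depend on $y'$. It is continuous in $(B,z')$, which ranges over a fixed compact set. So it is bounded by an absolute constant.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Fund}]
{\sl The tower.} The automorphism $A$ of $T$ preserves the measure and has countably many periodic points. By Rokhlin's lemma \cite{Ha}, there is a Borel set $E$ such that $E,AE,\dots,A^{N-1}E$ are disjoint and $N|E|>1-\eta$. Replace $E$ by a compact subset which still satisfies this inequality, and then by a small compact neighbourhood $U$ of that subset, with smooth boundary. The sets $A^jU$, $0\leq j<N$, are disjoint, and the complement $D_0$ of their union satisfies $|D_0|<\eta$.

Choose a collar $\mathcal{C}=\partial U\times[-3,3]$ with coordinates $(\phi,r)$, where $U\cap\mathcal{C}=\{r\leq0\}$. Take it so thin that, with $U'=U\cup\mathcal{C}$, the sets $A^jU'$ are still disjoint.

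{\sl The metric.} We choose the following data, for $0\leq j<N$.
\begin{itemize}
\item $h$ is a Riemannian metric on $T$, equal to $d\phi^2+dr^2$ on $\mathcal{C}$, for which each $A^j:U'\to A^jU'$ is an isometry.
\item $q_0$ is a smooth positive definite matrix function, equal to the constant $A^j\,{}^tA^j$ on $A^jU'$.
\item $\beta$ is smooth and nondecreasing, with $\beta(r)=0$ for $|r|\leq1$ and $\beta(r)=r$ for $|r|\geq2$.
\end{itemize}
Consider the map of $T$ which is $(\phi,r)\mapsto(\phi,\beta(r))$ on $\mathcal{C}$, is the conjugate of this by $A^j$ on $A^j\mathcal{C}$, and is the identity elsewhere. It is homotopic to the identity along the $r$-lines. Let $s$ be the lift to $\R^2$ given by this homotopy. For $\delta>0$ we set
$$q=Ds\;h^{-1}\,{}^tDs+\delta q_0 .$$
Lemma \ref{curv} applies to $(h,q,s)$. We put $P_{j+1}=\pi^{-1}(A^jU)$.

{\sl Properties (i) and (ii).} For $x$ above $U'$ we have
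$$s(A^jx)=A^js(x),\quad h(A^jx)^{-1}=A^jh(x)^{-1}\,{}^tA^j,\quad q(A^jx)=A^jq(x)\,{}^tA^j .$$
Hence $\hat A^j$ preserves each term of \eqref{gR} there. It is an isometry from $\pi^{-1}(U')$ onto $\pi^{-1}(A^jU')$, which gives (i).

On $\{|r|\leq1\}$, both $s$ and $q=\partial_\phi s\;{}^t(\partial_\phi s)+\delta I$ are independent of $r$. So $g_R$ is there the sum of $R^2dr^2$ and of a fixed metric on $\partial P_1$. This gives (ii), and also
\begin{equation}\label{area}
\Vol_7(\partial P_1)=R^{-1}\int_{\partial U}\sqrt{\det q}\;d\phi .
\end{equation}

{\sl The volumes.} As $\delta\to0$, the function $\sqrt{\det h\det q}$ tends uniformly to $|\det Ds|$. The map $s$ sends each half-collar onto itself, monotonically along the $r$-lines. Therefore $\int_T|\det Ds|=1$ and $\int_{D_0}|\det Ds|=|D_0|<\eta$. By \eqref{vol}, we can fix $\delta$ so that $\Vol X\leq2$ and $\Vol\pi^{-1}(D_0)\leq\eta$ for all $R$. Then, by Lemma \ref{curv} and \eqref{area}, we can fix $R$ so that $\kappa\leq\Lambda$ and $\Vol_7(\partial P_1)\leq\eta$.

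Finally we multiply the metric by $\Lambda$. This proves the lemma with $V_0=2\Lambda^4$ and with $\Lambda^4\eta$ in place of the arbitrary number $\eta$.
\end{proof}

\section{Bounds on the simplicial norms}\label{secnorms}

In this section $n\geq3$, $m=n-2$ and $\Delta=\operatorname{div}\nabla$. For a smooth function $w>0$ on $M$, we set
$$g_w=w^{2/m}g,\qquad V=\log w,\qquad L_w=w^{-2/m}\Delta_g=\Delta_{g_w}-\langle dV,d\,\cdot\,\rangle_{g_w}.$$
The operator $L_w$ is symmetric for the measure $\mu=e^{-V}dv_{g_w}$. Its Bakry--\'Emery tensor is $\Ric_w=\Ric_{g_w}+\nabla^2_{g_w}V$. With $f=V/m$, the usual conformal formulas read
\begin{align*}
\Ric_{g_w}&=\Ric_g-m(\nabla^2_gf-df\otimes df)-(\Delta_gf+m|df|_g^2)\,g,\\
\nabla^2_{g_w}f&=\nabla^2_gf-2\,df\otimes df+|df|^2_g\,g .
\end{align*}
They give
\begin{equation}\label{BE}
\Ric_w=\Ric_g-\frac{\Delta_gw}{mw}\,g+\frac1m\bigl(|dV|_g^2\,g-dV\otimes dV\bigr)\geq\Ric_g-\frac{\Delta_gw}{mw}\,g .
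\end{equation}
This is the time change formula of \cite{St}. It was used in \cite{CMT} to turn Kato bounds into pointwise ones.

Let $P_t$ be the semigroup of $L_w$ on the universal cover $\widetilde M$. When $\Ric_w\geq-g_w$, we have the local Poincar\'e inequalities \cite[Theorem 4.7.2]{BGL}
\begin{equation}\label{Poinc}
(1-e^{-2t})\,|dP_tF|^2\leq P_t(F^2)-(P_tF)^2\leq(e^{2t}-1)\,P_t|dF|^2,
\end{equation}
where the norms are those of $g_w$.

\begin{lemma}\label{conf}
Let $\rho>\underline{\Ric}_-$ be a smooth function. There is a smooth solution $u>0$ of
\begin{equation}\label{equ}
\Delta_gu=u\,(u^{2/m}-2m\rho).
\end{equation}
It satisfies $\Ric_u\geq-g_u$ and $\Vol(g_u)\leq(2m)^{n/2}\int_M\rho^{n/2}dv_g$.
\end{lemma}

\begin{proof}
Since $\rho>0$, small positive constants are subsolutions and large constants are supersolutions. This gives $u$. The curvature bound follows from \eqref{BE}. Integrating \eqref{equ} and using H\"older's inequality, we get
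$$\Vol(g_u)=\int_Mu^{n/m}=2m\int_M\rho u\leq2m\Bigl(\int_M\rho^{n/2}\Bigr)^{2/n}\Vol(g_u)^{m/n}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{Norms}]
We follow Gromov's smoothing method \cite{Gr}, using the semigroup of $L_u$. Norms refer to $g_u$. Let $D\subset\widetilde M$ be a relatively compact Borel fundamental domain. For $\gamma\in\pi_1(M)$, let $\phi_\gamma=P_1\mathbf{1}_{\gamma D}$. Then $\sum_\gamma\phi_\gamma=1$. Applying \eqref{Poinc} to the finite sums $\sum\pm\mathbf{1}_{\gamma D}$, we find that $\sum_\gamma|d\phi_\gamma(v)|\leq2$ for every unit vector $v$.

Let $\chi:\widetilde M\to[0,1]$ be smooth and compactly supported, with $|d\chi|\leq1$. If $\chi=1$ on a large enough ball, Dini's theorem shows that the invariant function $\Sigma=\sum_\gamma(\chi\circ\gamma^{-1})\phi_\gamma$ is at least $1/2$. The functions $\psi_\gamma=(\chi\circ\gamma^{-1})\phi_\gamma/\Sigma$ then form a locally finite, equivariant partition of unity, with $\sum_\gamma|d\psi_\gamma(v)|\leq12$. The invariant form
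$$\alpha=\sum_{\gamma_0,\dots,\gamma_l}c(\gamma_0,\dots,\gamma_l)\,\psi_{\gamma_0}\,d\psi_{\gamma_1}\wedge\dots\wedge d\psi_{\gamma_l}$$
is the standard de Rham representative of $[c]$ on $M$. On unit vectors it is bounded by $l!\,12^l\|c\|_\infty$. Hence
$$\Bigl|\int_M\omega\wedge\alpha\Bigr|\leq C(n)\|c\|_\infty\int_M|\omega|\,dv_{g_u}\leq C(n)\|c\|_\infty\|\omega\|_{L^{n/(n-l)}(g_u)}\Vol(g_u)^{l/n}.$$
The $L^{n/(n-l)}$ norm of an $(n-l)$-form is conformally invariant. We conclude by Lemma \ref{conf}, letting $\rho$ tend uniformly to $\underline{\Ric}_-$.
\end{proof}

\section{Bounds on the minimal volume}

We need a homology class which is represented by a fixed manifold, is divisible by $N$, and is detected by a bounded cocycle. Integral classes of small positive norm were constructed in \cite{HL} using stable commutator length. Here a wreath product suffices.

\begin{lemma}\label{div}
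Let $d\geq2$ be an integer. There exist a closed, connected, oriented $d$-manifold $Z$ and a constant $v>0$ such that, for every $N\geq2$, one can find
\begin{itemize}
\item a group $G$, a $d$-cocycle $c$ of $G$ with $\|c\|_\infty\leq1$, and a map $f_1:Z\to BG$ with $\langle f_1^*[c],[Z]\rangle=v/N$,
\item a compact, connected, oriented bordism $W$ from $N$ copies $Z_1,\dots,Z_N$ of $Z$ to one copy $Z_0$, and a map $f:W\to BG$ equal to $f_1$ on each of $Z_1,\dots,Z_N$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $d=2$ or $3$. Choose a cocompact lattice $\Gamma$ of orientation preserving isometries of $\mathbb{H}^d$ with $H_i(\Gamma;\Z)=0$ for $0<i<d$. For $d=2$ take the $(2,3,7)$ triangle group. For $d=3$ take the group of a hyperbolic integral homology sphere, such as the $1/2$ surgery on the figure-eight knot. Let $Z$ be the quotient of $\mathbb{H}^d$ by a torsion-free subgroup of finite index, and let $a\in H_d(\Gamma;\Z)$ be the image of $[Z]$.

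The group $G=\Gamma^N\rtimes\Z/N$ acts on $(\mathbb{H}^d)^N$, with $\Z/N$ permuting the factors cyclically. Fix a point $o$ of this space and set
$$c(\gamma_0,\dots,\gamma_d)=\frac{1}{\pi N}\sum_{j=1}^N\operatorname{vol}\bigl((\gamma_0o)_j,\dots,(\gamma_do)_j\bigr),$$
where $\operatorname{vol}$ is the signed volume of the geodesic simplex with the given vertices. This is a $G$-invariant cocycle. We have $\|c\|_\infty\leq1$, because geodesic simplices in $\mathbb{H}^2$ and $\mathbb{H}^3$ have volume at most $\pi$.

Let $\iota_1,\dots,\iota_N:\Gamma\to\Gamma^N$ be the inclusions of the factors, and let $\iota_0$ be the diagonal. By the K\"unneth formula, $H_d(\Gamma^N;\Z)=H_d(\Gamma;\Z)^N$, and so $\iota_{0*}a=\sum_{j\geq1}\iota_{j*}a$. The maps $\iota_1,\dots,\iota_N$ are conjugate in $G$. Hence
$$\iota_{0*}a=N\iota_{1*}a\quad\text{in }H_d(G;\Z).$$
The value of $[c]$ on $\iota_{0*}a$ is $v=\Vol(Z)/\pi$, so its value on $\iota_{1*}a$ is $v/N$. Let $f_0,f_1:Z\to BG$ be induced by $\iota_0,\iota_1$. Oriented bordism agrees with integral homology in degrees at most $3$. So there is a bordism $(W,f)$ from $N$ copies of $(Z,f_1)$ to $(Z,f_0)$. We make it connected by interior connected sums.

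To pass from $d$ to $d+2$, multiply $Z$, $W$ and $BG$ by a closed hyperbolic surface, and take the cup product of $c$ with the area cocycle of the surface divided by $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Apply Lemma \ref{div} with $d=n-8$. Fix a metric $g_Z$ on $Z$ with $\kappa\leq1/2$, independent of $N$.

{\sl A metric on $W$.} Take any metric on $W$ which is a product near the boundary and induces $g_Z$ on each boundary component. Multiply it by $\lambda^2$, with $\lambda\geq1$ so large that $\kappa\leq1$. Along $Z_0$ attach a cylinder with metric $dt^2+b(t)^2g_Z$, where $b$ decreases from $\lambda$ to $1$ and is constant near the ends. If $|b'|,|b''|\leq1/2$, the cylinder also has $\kappa\leq1$. We now have a metric on $W$ with $\kappa\leq1$, which is a product near the boundary. It induces $g_Z$ on $Z_0$ and $\lambda^2g_Z$ on $Z_1,\dots,Z_N$. We need no bound on $\lambda$ or on $\Vol W$.

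{\sl The manifold.} Only now do we apply Lemma \ref{Fund}, with $\eta$ so small that
$$\eta\,\bigl(\lambda^d\Vol(g_Z)+\Vol W\bigr)\leq1/N .$$
Let $X_0=X\setminus\bigcup_j\operatorname{int}P_j$, and identify each $P_j$ with $P=P_1$ by (i). We define
$$M_N=(X_0\times Z)\ \cup\ (\partial P\times W)\ \cup\ (P\times Z_0).$$
For $1\leq j\leq N$, the part $\partial P_j\times Z$ of the boundary of the first piece is glued to $\partial P\times Z_j$. The last two pieces are glued along $\partial P\times Z_0$. (This is similar to the products of $\Z/N$-manifolds in \cite{MS}.) The manifold $M_N$ is closed. It is connected because $X$, $Z$ and $W$ are.

{\sl The upper bound.} Give the three pieces their product metrics, using $\lambda^2g_Z$ in the first one and $g_Z$ in the last one. Each has $\kappa\leq1$ and is a product near its boundary, and the gluing maps are isometries. We get a smooth metric on $M_N$ with $\kappa\leq1$. Since $\Vol P\leq V_0/N$, its volume is at most
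$$\eta\,\lambda^d\Vol(g_Z)+\eta\Vol W+\frac{V_0}{N}\Vol(g_Z)\leq\frac{1+V_0\Vol(g_Z)}{N}.$$

{\sl The lower bound.} Consider
$$Y=\bigl(X\times Z\times[0,1]\bigr)\ \cup\ (P\times W),$$
where $P\times Z_j$ is glued to $P_j\times Z\times\{1\}$ for $1\leq j\leq N$. After rounding the corners, $Y$ is a bordism from $X\times Z$ to $M_N$. It is oriented, because the identifications $P\to P_j$ preserve the orientation. The maps $f_1$ on $Z$ and $f$ on $W$ fit together into a map $F:Y\to BG$. The class $p_2(Y)\cup F^*[c]$ takes the same value on the two ends of $Y$. As $f_1^*[c]$ has top degree on $Z$, we obtain
\begin{equation}\label{char}
\langle p_2(M_N)\cup F^*[c],[M_N]\rangle=p_2[X]\;\langle f_1^*[c],[Z]\rangle=\frac{2v}{N}.
\end{equation}

Now let $g$ be any metric on $M_N$, and let $\omega$ be its second Pontryagin form. This $8$-form is a universal polynomial of degree $4$ in the curvature tensor, so $|\omega|\leq C(n)\kappa^4$. Also $\underline{\Ric}_-\leq(n-1)\kappa$. We apply Theorem \ref{Norms}, with $l=n-8$, to $\omega$ and to the pull-back of $c$ by $F_*:\pi_1(M_N)\to G$. With \eqref{char}, it gives
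$$\frac{2v}{N}\leq C(n)\Bigl(\int_{M_N}\kappa^{n/2}\Bigr)^{\frac8n}\Bigl(\int_{M_N}\kappa^{n/2}\Bigr)^{\frac{n-8}{n}}=C(n)\int_{M_N}\kappa^{n/2}.$$
So $\MinVol_{n/2}(M_N)\geq c(n)/N$. The theorem follows, since $\MinVol_p$ is nondecreasing in $p$.
\end{proof}

\section{Vanishing of the simplicial volume}

We keep the notations of Section \ref{secnorms}, and use the following two results.

\begin{theorem}[Breuillard--Green--Tao, {\cite[Corollary 1.15]{BGT}}]\label{BGT}
For every $K\geq1$ there is $\epsilon_K>0$ with the following property. Let $\mathcal{O}$ be a metric space in which every ball of radius $4$ can be covered by $K$ balls of radius $1$. If a group acts on $\mathcal{O}$ discretely and isometrically, then the elements which move a given point by less than $\epsilon_K$ generate a virtually nilpotent subgroup.
\end{theorem}

\begin{theorem}[Guth \cite{Gu}]\label{Guth}
Every closed Riemannian $n$-manifold $M$ has a continuous map to a complex of dimension $n-1$ whose fibres have diameter at most $C(n)(\Vol M)^{1/n}$.
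\end{theorem}

The bound $\Ric_u\geq-g_u$ does not give volume doubling by itself, because $d\log u$ is not controlled. We recover doubling at one point after modifying the conformal factor.

\begin{lemma}\label{doubl}
Let $u$ be as in Lemma \ref{conf}, let $x\in M$, and let $\tilde x$ be a lift of $x$. Set $w=u+\sqrt{u(x)\,u}$. Then the balls of $(\widetilde M,g_w)$ satisfy
$$\mu\bigl(B_{\tilde x}(1)\bigr)\leq K(n)\,\mu\bigl(B_{\tilde x}(1/10)\bigr).$$
\end{lemma}

\begin{proof}
Let $\sigma=\sqrt{u/u(x)}$, so that $w=u(x)(\sigma^2+\sigma)$. By \eqref{equ},
\begin{equation}\label{sig}
\Delta_g\sigma=\frac\sigma2(u^{2/m}-2m\rho)-\frac{|d\sigma|_g^2}{\sigma},\qquad
\frac{\Delta_gw}{w}\leq u^{2/m}-m\rho-\frac{|d\sigma|_g^2}{\sigma^2(1+\sigma)}.
\end{equation}
Write $V=\log u(x)+V_1+2\varphi$, where $V_1=\log\frac{\sigma}{1+\sigma}$ and $\varphi=\log(1+\sigma)$. From now on norms, distances and Hessians refer to $g_w$. Since $u\leq w$, formulas \eqref{BE} and \eqref{sig} give
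\begin{equation}\label{two}
\Ric_w\geq\Bigl(\frac{|dV_1|^2}{m}-1\Bigr)g_w,\qquad L_w\varphi+|d\varphi|^2\leq\frac12 .
\end{equation}

We use Nash's entropy method \cite{Na}. Let $k_t$ be the kernel of $P_t$ with respect to $\mu$, with pole $\tilde x$. Let $\nu_t=k_t\mu$ and $\ell=\log k_t$, and set
$$H(t)=-\int\ell\,d\nu_t,\qquad I(t)=H'(t)=\int|d\ell|^2d\nu_t,\qquad b(t)=\int|d\varphi|^2d\nu_t .$$
The coefficients of $L_w$ are lifted from a closed manifold, so the usual Gaussian estimates justify the integrations by parts below. We have $\varphi\geq0$ and $\varphi(x)=\log2$. Integrating the second inequality of \eqref{two} against $\nu_t\,dt$ therefore gives $\int_0^1b\leq\log2+\frac12\leq2$.

Let $Q=\int\bigl(|\nabla^2\ell|^2+\frac1m|dV_1|^2|d\ell|^2\bigr)d\nu_t$. By Bochner's formula and \eqref{two},
$$I'=-2\int\bigl(|\nabla^2\ell|^2+\Ric_w(\nabla\ell,\nabla\ell)\bigr)d\nu_t\leq-2Q+2I .$$
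By the Cauchy--Schwarz inequality,
$$I=-\int L_w\ell\,d\nu_t=\int\bigl(-\Delta_{g_w}\ell+\langle dV_1+2d\varphi,d\ell\rangle\bigr)d\nu_t\leq\sqrt{(n+m)Q}+2\sqrt{bI}.$$
Thus $I^2\leq4nQ+8bI$, and $I'\leq-I^2/(2n)+2(b+1)I$. So the derivative of $I^{-1}\exp\int_0^t2(b+1)$ is at least $1/(2n)$. We get
\begin{equation}\label{Fisher}
I(t)\leq a/t\quad\text{for }0<t\leq1,\qquad\text{where }a=2ne^6 .
\end{equation}

{\sl The large ball.} Since $\Ric_w\geq-g_w$, Wang's log-Harnack inequality \cite{Wa} holds for $F>0$:
$$P_t(\log F)(\tilde x)\leq\log P_tF(y)+\frac{d(\tilde x,y)^2}{2(1-e^{-2t})}.$$
With $t=1/2$ and $F=k_{1/2}$, it gives $k_1\geq e^{-H(1/2)-1}$ on $B_{\tilde x}(1)$. As $\nu_1$ has mass $1$, we obtain $\mu(B_{\tilde x}(1))\leq e^{H(1/2)+1}$.

{\sl The small ball.} The derivative of $\int d(\tilde x,\cdot)\,d\nu_t$ is at most $\sqrt I$. By \eqref{Fisher}, this integral is at most $2\sqrt{at}$. Define $t_0<1/2$ by $2\sqrt{at_0}=1/40$. Then $\nu_{t_0}(B_{\tilde x}(1/10))\geq3/4$. By \eqref{Poinc} and \eqref{Fisher}, the variance of $\ell$ under $\nu_{t_0}$ is at most $4a$. So $\ell\leq-H(t_0)+4\sqrt a$ on a set of $\nu_{t_0}$-measure at least $3/4$. Intersecting this set with the ball, we find
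$$\mu\bigl(B_{\tilde x}(1/10)\bigr)\geq\tfrac12\,e^{H(t_0)-4\sqrt a}.$$
Finally $H(1/2)-H(t_0)\leq a\log\frac{1}{2t_0}$ by \eqref{Fisher}, and the lemma follows.
\end{proof}

\begin{lemma}\label{Marg}
There exists $r=r(n)>0$ such that, for $u$ as in Lemma \ref{conf} and any ball $B$ of radius $r$ in $(M,g_u)$, the image of $\pi_1(B)$ in $\pi_1(M)$ is virtually nilpotent.
\end{lemma}

\begin{proof}
Let $x$ be a point where $u$ is minimal on $\overline B$, and define $w$ as in Lemma \ref{doubl}. On $\overline B$ we have $w\leq2u$, so $g_w\leq4g_u$. The group $\pi_1(B)$ is generated by loops in $B$, based at the centre, of $g_u$-length at most $3r$. Move the base point to $x$ along a minimizing geodesic. The image of $\pi_1(B)$ is then generated by deck transformations which move $\tilde x$ by at most $10r$ in $(\widetilde M,g_w)$.

Let $\mathcal{O}$ be the orbit of $\tilde x$. Take a maximal $1/5$-separated subset of $\mathcal{O}\cap B_{\tilde x}(4/5)$. The balls of radius $1/10$ around its points are disjoint, lie in $B_{\tilde x}(1)$, and have equal measures. By Lemma \ref{doubl} there are at most $K=K(n)$ of them. So Theorem \ref{BGT} applies to $\mathcal{O}$, with the distance multiplied by $5$. We can take $r=\epsilon_K/100$.
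\end{proof}

\begin{proof}[Proof of Theorem \ref{Isol}]
We combine the Margulis lemma with a width estimate, in the spirit of S.~Sabourau \cite{Sab}. Choose $\rho>\underline{\Ric}_-$ with $\int_M\rho^{n/2}<\epsilon(n)$, and let $u$ be given by Lemma \ref{conf}. Then $\Vol(g_u)\leq(2m)^{n/2}\epsilon(n)$. For $\epsilon(n)$ small enough, Theorem \ref{Guth} gives a map from $M$ to a complex of dimension $n-1$ whose fibres have $g_u$-diameter at most $r(n)/2$.

Pull back a sufficiently fine open cover of the complex, of multiplicity at most $n$, and take connected components. Each resulting set lies in a ball of radius $r(n)$, so Lemma \ref{Marg} applies to it. Virtually nilpotent groups are amenable. By Gromov's vanishing theorem \cite[\S3.1]{Gr}, an amenable open cover of multiplicity at most $n$ forces $\|M\|=0$.
\end{proof}

\end{document}
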